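\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\s}{{\mathfrak s}}
\newcommand{\cc}{{\mathfrak c}}
\newcommand{\kk}{{\mathfrak k}}
\newcommand{\e}{{\mathrm e}}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\depth}{depth}

\title{Centerpoints for intermediate sums and Oertel's conjecture}
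\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\p\subset\R^n\times\R^d$ be a convex body and let $L=\{0\}\times\R^d$. The intermediate sum
\[
S^L(\p)=\sum_{z\in\Z^n}\vol_d\{\,y:(z,y)\in\p\,\}
\]
measures the mixed-integer points of $\p$. Oertel conjectured a Gr\"unbaum inequality for it: there should be a mixed-integer point such that every closed halfspace containing it carries at least the fraction $2^{-n}(\frac d{d+1})^d$ of $S^L(\p)$. Helly's theorem for mixed-integer points gives the fraction $2^{-n}/(d+1)$.

We first prove that the fraction $2^{-n}/(35(n+4))$ can always be reached, whatever the value of $d$, and also for sums weighted by a log-concave function. It follows that, for a fixed number of integer variables, the oracle complexity of mixed-integer convex minimization is linear in the number of continuous variables.

We then show that the conjecture itself is false. Explicit rational polytopes violate it for every $d\ge4$ and all large $n$. Its weaker form, with the fraction $2^{-n}/\e$, is false too.
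\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $n$ and $d$ are positive integers, $V=\R^n\times\R^d$, and $L=\{0\}\times\R^d$. A point of $\Z^n\times\R^d$ is called a \emph{mixed-integer point}. The \emph{slices} of a bounded convex set $\p\subset V$ are the sets
\[
\p_z=\{\,y\in\R^d:(z,y)\in\p\,\},\qquad z\in\Z^n.
\]
Given a weight $h$ on $\p$, the \emph{intermediate sum} is
\begin{equation}\label{eq:SL}
S^L(\p,h)=\sum_{z\in\Z^n}\int_{\p_z}h(z,y)\dd y .
\end{equation}
We omit $h$ when $h=1$. Every rational subspace of a space with a lattice takes the above form in a suitable lattice basis.

Barvinok \cite{Barvinok} introduced these sums in order to compute the highest Ehrhart coefficients of a simplex. Baldoni, Berline, K\"oppe and Vergne \cite{BBKV} developed algorithms for them. With De Loera \cite{BBDKV}, they proved that $S^L(\p,h)$ is piecewise quasi-polynomial in the positions of the facets of a polytope $\p$, when the weight is a polynomial and the facet normals are fixed and rational. In optimization, $S^L(\p)$ is known as the \emph{mixed-integer volume}. It is the natural measure of progress for a cutting-plane method.

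The results of \cite{BBDKV} describe exactly how $S^L(\p\cap H,h)$ varies when a rational halfspace $H$ moves parallel to itself. Here we ask how small this quantity can be when $H$ turns freely around a well-chosen mixed-integer point. We prove a lower bound which does not depend on $d$, and we disprove the bound which was conjectured to be optimal.

\subsection{Mixed-integer centerpoints}

The following notions are taken from Oertel \cite{Oertel} and Basu and Oertel \cite{BO}.

\begin{definition}
The \emph{depth} of a point $x\in V$ is
\[
\depth(x)=\inf\{\,S^L(\p\cap H,h): H\text{ is a closed halfspace containing }x\,\}.
\]
We denote by $D(\p,h)$ the supremum of $\depth(x)$ over the mixed-integer points of $\p$. A mixed-integer point of largest depth is a \emph{centerpoint}. Finally, $F(n,d)$ is the infimum of $D(\p)/S^L(\p)$ over all compact convex sets $\p\subset V$ with $S^L(\p)>0$.
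\end{definition}

Put
\[
\gamma_d=\Bigl(\frac d{d+1}\Bigr)^d .
\]
This sequence decreases to $1/\e$. In the absence of integer variables, Gr\"unbaum's inequality \cite{Grunbaum} says that the best fraction is $\gamma_d$. In the absence of continuous variables, Doignon's theorem \cite{Doignon} shows that it is $2^{-n}$. The two extremal examples can be combined.

\begin{example}\label{ex:prism}
Let $\s\subset\R^d$ be a $d$-dimensional simplex and let $\p=[0,1]^n\times\s$. There are $2^n$ slices, and a halfspace can isolate any one of them (Lemma~\ref{lem:isolate}). Hence $F(n,d)\le2^{-n}\gamma_d$.
\end{example}

\begin{conjecture}[Oertel \cite{Oertel}, see also \cite{BO}]\label{conj}
For all $n$ and $d$, one has $F(n,d)\ge2^{-n}\gamma_d$. In particular, $F(n,d)\ge2^{-n}/\e$.
\end{conjecture}

The Helly number of $\Z^n\times\R^d$ is $2^n(d+1)$ \cite{Hoffman,AW}. This gives
\begin{equation}\label{eq:helly}
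F(n,d)\ge\frac1{2^n(d+1)},
\end{equation}
see \cite{BO}, and settles the case $d=1$. Basu and Oertel proved the conjecture for bodies of large lattice width. Cristi and Salas \cite{CS} proved it when the projection of $\p$ on $\R^n$ contains a ball whose radius is a polynomial in $n$ and $d$. Cheng and Basu \cite{CB} lowered this radius to a linear function of $n+d$. All these thresholds grow with $d$. For arbitrary bodies, we know of no earlier lower bound which stays away from zero as $d\to\infty$, even for $n=1$.

\subsection{First contribution: A bound which does not depend on the number of continuous variables}

Our first result is the following. Theorem~\ref{th:lower} is a more precise version.

\begin{theorem}\label{th:lower-intro}
Let $\p\subset\R^n\times\R^d$ be a bounded convex set and let $h\ge0$ be a bounded log-concave function on $\p$, with $S^L(\p,h)>0$. There is a mixed-integer point $x\in\p$ such that every closed halfspace $H$ containing $x$ satisfies
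\[
S^L(\p\cap H,h)\ \ge\ \frac{S^L(\p,h)}{35\,(n+4)\,2^n}.
\]
\end{theorem}

Together with Example~\ref{ex:prism}, this determines $F(n,d)$ up to a factor $O(n)$, uniformly in $d$. The admissible weights include all products of affine functions which are non-negative on $\p$.

The main motivation for Conjecture~\ref{conj} is the number of oracle calls needed to minimize a convex function over the mixed-integer points of a convex set. Leaving aside a logarithmic factor which accounts for the accuracy, the bounds in \cite{Basu,BJKM} are $2^nd$ from below and $2^nd(n+d)$ from above. Theorem~\ref{th:lower-intro} gives the upper bound $2^nn(n+d)$ (Corollary~\ref{cor:oracle}). For fixed $n$, this closes the gap between $d$ and $d^2$.

\subsection{Second contribution: A counterexample}

\begin{theorem}\label{th:counter}
There is an absolute constant $\kappa>0$ with the following property. For every $d\ge4$ and every $n\ge480\,000$, there is a rational polytope $\p\subset\R^n\times\R^d$ with $S^L(\p)>0$ such that
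\[
D(\p)\le(1-\kappa)\,2^{-n}\gamma_d\,S^L(\p).
\]
Thus Conjecture~\ref{conj} is false. Moreover, $F(n,d)<2^{-n}/\e$ for these $n$ and all sufficiently large $d$.
\end{theorem}

The constant $\kappa$ which we obtain is extremely small, and we have not tried to minimize $n$. Our results do not decide whether $2^nF(n,d)$ is bounded below by a positive absolute constant. They also leave Conjecture~\ref{conj} open for $d=2,3$ and for small $n$.

\subsection{Techniques of this paper}

The bound \eqref{eq:helly} spends $d+1$ halfspaces to cover a slice. We do not try to cover it. We run the center of gravity method of Levin \cite{Levin} and Newman \cite{Newman} inside one slice $\p_z$, and stop as soon as its mass is smaller than that of the slices to which we compare it. The number of cuts is then the logarithm of a ratio of masses, and $d$ does not appear. By log-concavity, these cuts must also have reduced one slice in each pair placed symmetrically about $z$.

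Such pairs are abundant, because two lattice points of the same parity have an integral midpoint. This is the observation behind Doignon's theorem. We count the pairs by averaging over $z$, in the spirit of Stein's bound \cite{Stein} for the largest symmetric subset of a convex body. The logarithm disappears when we integrate over all mass levels. The factor $n$ in Theorem~\ref{th:lower-intro} is the number of levels which matter in a parity class.

The counterexample uses the room left by this logarithm. Starting from a cube of simplices, we attach many small slices next to one vertex of the cube. They come in three colours, and their shapes are chosen so that a halfspace through the slice over that vertex needs to meet only one colour. This vertex then accounts for a total mass of nearly three times its depth. A simplex accounts for only $1/\gamma_d<\e<3$ times its depth.

\section{Slices and depth}

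\subsection{Notations}

We write points of $V$ as $(z,y)$, with $z\in\R^n$ and $y\in\R^d$. The standard basis of $\R^n$ is $e_1,\dots,e_n$. A \emph{weight} on a bounded convex set $\p$ is a bounded log-concave function $h\ge0$. Convex sets need not be closed.

For a convex subset $\cc\subseteq\p$ and $z\in\Z^n$, the \emph{mass} of the slice $\cc_z$ is
\[
m_z(\cc)=\int_{\cc_z}h(z,y)\dd y .
\]
We abbreviate $m_z=m_z(\p)$. Only finitely many of these numbers are non-zero. A \emph{parity class} is a coset $\pi\in\Z^n/2\Z^n$.

\subsection{Two classical inequalities}

The first is the Pr\'ekopa--Leindler inequality \cite[Section~7]{Gardner}. If non-negative integrable functions on $\R^d$ satisfy $f(\frac{y+y'}2)^2\ge f_1(y)f_2(y')$ for all $y,y'$, then $(\int f)^2\ge\int f_1\int f_2$. Applied to three slices of a convex set $\cc\subseteq\p$, it gives
\begin{equation}\label{eq:PL}
m_z(\cc)^2\ge m_u(\cc)\,m_v(\cc)\qquad\text{for }u,v,z\in\Z^n\text{ with }u+v=2z .
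\end{equation}

The second is Gr\"unbaum's inequality for log-concave densities \cite[Lemma~5.12]{LV}. Every closed halfspace which contains the barycenter of a log-concave probability density has probability at least $1/\e$.

Suppose that $m_z(\cc)>0$, and let $y$ be the barycenter of $\cc_z$ for the weight $h(z,\cdot)$. Then $y\in\cc_z$. A closed halfspace $H\subset V$ containing $(z,y)$ either contains $\{z\}\times\R^d$ or meets it in a closed halfspace. In both cases,
\begin{equation}\label{eq:Gr}
m_z(\cc\setminus H)\le(1-1/\e)\,m_z(\cc).
\end{equation}

\subsection{Isolating a slice}

In this subsection $h=1$ and $\p$ is compact.

\begin{lemma}\label{lem:isolate}
Let $z\in\Z^n$. Assume that $\p_z$ is a $d$-dimensional simplex. Assume also that a linear form $\phi$ on $\R^n$ satisfies $\phi(u)<\phi(z)$ for all $u\in\Z^n\setminus\{z\}$ with $\p_u\neq\emptyset$. Then $\depth(z,y)\le\gamma_d\,m_z$ for every $y\in\p_z$.
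\end{lemma}

\begin{proof}
Choose a barycentric coordinate $b$ of $\p_z$ with $b(y)\ge\frac1{d+1}$. The halfspace
\[
H=\Bigl\{\,(u,y'):b(y')-\tfrac1{d+1}\ge T\bigl(\phi(z)-\phi(u)\bigr)\Bigr\}
\]
contains $(z,y)$. It meets $\p_z$ in a homothetic copy of $\p_z$ of ratio $\frac d{d+1}$. For large $T$, it misses all the other slices.
\end{proof}

\begin{lemma}\label{lem:product}
Let $\p'=[0,1]\times\p\subset\R^{n+1}\times\R^d$. Then $S^L(\p')=2S^L(\p)$ and $D(\p')\le D(\p)$.
\end{lemma}

\begin{proof}
The first assertion is clear. For the second, by symmetry it suffices to consider a mixed-integer point $(0,x)$ of $\p'$. Let $H=\{g\ge0\}$ be a halfspace of $V$ containing $x$, and let $T>\max_\p g$. The halfspace $\{(t,x'):g(x')\ge Tt\}$ contains $(0,x)$, misses $\{1\}\times\p$, and meets $\{0\}\times\p$ in $\{0\}\times(\p\cap H)$.
\end{proof}

\section{The lower bound}

In the first three subsections, we fix a bounded convex set $\p$ and a weight $h$. We write $S=S^L(\p,h)$ and $D=D(\p,h)$, and we assume that $S>0$. We put
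\[
\beta=-\ln(1-1/\e)=0.4586\dots
\]

\subsection{Successive cuts through one slice}

\begin{lemma}\label{lem:cuts}
Let $z\in\Z^n$, let $k\ge1$ be an integer and let $\eta>0$. There is a convex set $\cc\subseteq\p$ such that
\[
m_z(\cc)\le\e^{-\beta k}m_z\qquad\text{and}\qquad S-S^L(\cc,h)\le k(D+\eta).
\]
\end{lemma}

\begin{proof}
We construct convex sets $\p=\cc^0\supseteq\cc^1\supseteq\dots\supseteq\cc^k=\cc$. If $m_z(\cc^i)=0$, put $\cc^{i+1}=\cc^i$. Otherwise, let $y_i$ be the weighted barycenter of the slice $\cc^i_z$. Then $(z,y_i)$ is a mixed-integer point of $\p$, so its depth with respect to $\p$ is at most $D$. Hence it lies in a closed halfspace $H_i$ with $S^L(\p\cap H_i,h)\le D+\eta$. Put $\cc^{i+1}=\cc^i\setminus H_i$.

Each step removes a total mass of at most $D+\eta$. By \eqref{eq:Gr}, we also have $m_z(\cc^{i+1})\le\e^{-\beta}m_z(\cc^i)$.
\end{proof}

\begin{definition}
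For $z\in\Z^n$ and $t>0$, let
\[
N(z,t)=\#\{\,u\in\Z^n: m_u\ge t\text{ and }m_{2z-u}\ge t\,\}.
\]
\end{definition}

The next estimate is the key step.

\begin{proposition}\label{prop:pairs}
If $t>m_z$, then $N(z,t)=0$. If $0<t\le m_z$, then
\[
t\,N(z,t)\le4D\Bigl(1+\frac1\beta\ln\frac{2m_z}t\Bigr).
\]
\end{proposition}

\begin{proof}
The first assertion follows from \eqref{eq:PL}.

Assume that $t\le m_z$. Let $k$ be the smallest integer larger than $\frac1\beta\ln(2m_z/t)$, and let $\cc$ be given by Lemma~\ref{lem:cuts}. Then $m_z(\cc)<t/2$. Consider the set
\[
B=\{\,u\in\Z^n:m_u\ge t\text{ and }m_u(\cc)<t/2\,\}.
\]
Let $u$ be counted by $N(z,t)$. By \eqref{eq:PL} applied to $\cc$, we have $m_u(\cc)\,m_{2z-u}(\cc)<t^2/4$. So $u$ or $2z-u$ belongs to $B$. It follows that $\#B\ge N(z,t)/2$.

Every slice indexed by $B$ loses a mass of at least $t/2$ when we pass from $\p$ to $\cc$. Therefore
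\[
\frac{t\,N(z,t)}4\le S-S^L(\cc,h)\le k(D+\eta).
\]
The integer $k$ does not depend on $\eta$, and we let $\eta$ tend to $0$.
\end{proof}

\subsection{The distribution of mass in the parity classes}

For a parity class $\pi$ and $t>0$, put
\[
\nu_\pi(t)=\#\{\,u\in\pi:m_u\ge t\,\},\qquad T_\pi=\max_{u\in\pi}m_u .
\]
Then
\begin{equation}\label{eq:layers}
S=\sum_\pi\int_0^{T_\pi}\nu_\pi(t)\dd t .
\end{equation}
Classes with $T_\pi=0$ play no role and are omitted from all sums.

\begin{proposition}\label{prop:second}
We have
\[
\sum_\pi\int_0^\infty t\,\nu_\pi(t)^2\dd t\le19\,D\,S .
\]
\end{proposition}

\begin{proof}
Two lattice points belong to the same class if and only if their midpoint is a lattice point. Counting ordered pairs according to their midpoint, we get
\[
\sum_\pi\nu_\pi(t)^2=\sum_{z\in\Z^n}N(z,t).
\]
Multiply by $t$, integrate, and apply Proposition~\ref{prop:pairs}. Since $\int_0^m\ln(2m/t)\dd t=m(1+\ln2)$, the result is at most
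\[
4D\Bigl(1+\frac{1+\ln2}\beta\Bigr)\sum_zm_z .
\]
Finally, $4\bigl(1+(1+\ln2)/\beta\bigr)<18.8$.
\end{proof}

The masses $T_\pi$ of different classes may be of unrelated sizes. Within a class, however, the levels far below $T_\pi$ are negligible.

\begin{lemma}\label{lem:tail}
For every class $\pi$ and $0<\theta<1$,
\[
\int_0^{\theta T_\pi}\nu_\pi(t)\dd t\le2\sqrt\theta\,S .
\]
\end{lemma}

\begin{proof}
Let $\nu(s)=\#\{z\in\Z^n:m_z\ge s\}$, so that $\int_0^\infty\nu(s)\dd s=S$. Choose $u_0\in\pi$ with $m_{u_0}=T_\pi$. The map $u\mapsto(u+u_0)/2$ is an injection of $\pi$ into $\Z^n$. By \eqref{eq:PL}, it sends a point of mass at least $t$ to a point of mass at least $\sqrt{tT_\pi}$. Hence $\nu_\pi(t)\le\nu(\sqrt{tT_\pi})$. The substitution $s=\sqrt{tT_\pi}$ now gives
\[
\int_0^{\theta T_\pi}\nu_\pi(t)\dd t
\le\int_0^{\sqrt\theta\,T_\pi}\frac{2s}{T_\pi}\,\nu(s)\dd s
\le2\sqrt\theta\,S .\qedhere
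\]
\end{proof}

\subsection{Existence of a deep point}

For each class, consider the ratio of $T_\pi$ to the average of the non-zero masses $m_u$, $u\in\pi$. Let $Q\ge1$ be the largest of these ratios.

\begin{theorem}\label{th:lower}
There is a mixed-integer point $x\in\p$ such that
\[
\depth(x)\ge\frac{S}{25\cdot2^n\,\ln\min(4^{n+4},\,8Q)} .
\]
\end{theorem}

Since $25\ln4<35$, this implies Theorem~\ref{th:lower-intro}.

\begin{proof}
Let $\theta=1/\min(4^{n+4},8Q)$. We claim that
\begin{equation}\label{eq:tail}
\sum_\pi\int_0^{\theta T_\pi}\nu_\pi(t)\dd t\le\frac S8 .
\end{equation}
If $\theta=4^{-n-4}$, Lemma~\ref{lem:tail} bounds the sum by $2^n\cdot2\cdot2^{-n-4}S=S/8$. If $\theta=1/(8Q)$, the integral for the class $\pi$ is at most
\[
\theta\,T_\pi\,\#\{u\in\pi:m_u>0\}\le\theta\,Q\sum_{u\in\pi}m_u ,
\]
and \eqref{eq:tail} follows again.

By \eqref{eq:layers}, \eqref{eq:tail} and the Cauchy--Schwarz inequality,
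\begin{align*}
\Bigl(\frac78\,S\Bigr)^2
&\le\Bigl(\sum_\pi\int_{\theta T_\pi}^{T_\pi}\nu_\pi(t)\dd t\Bigr)^2\\
&\le\Bigl(\sum_\pi\int_{\theta T_\pi}^{T_\pi}\frac{\mathrm dt}t\Bigr)
\Bigl(\sum_\pi\int_0^\infty t\,\nu_\pi(t)^2\dd t\Bigr).
\end{align*}
The first factor is at most $2^n\ln(1/\theta)$. The second is at most $19DS$, by Proposition~\ref{prop:second}. Thus
\[
D\ge\frac{49}{64\cdot19}\cdot\frac S{2^n\ln(1/\theta)}>\frac S{25\cdot2^n\ln(1/\theta)} .
\]
The last inequality is strict, so the bound is reached by some mixed-integer point of~$\p$.
\end{proof}

\begin{remark}
The number $Q$ is at most the largest ratio between two non-zero masses. It is also at most the largest number of slices of positive mass in one parity class. When either quantity is bounded, Theorem~\ref{th:lower} gives the order of magnitude $2^{-n}$ predicted by Oertel.
\end{remark}

\subsection{Application to mixed-integer convex minimization}

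We use the centerpoint method of \cite{BO}. Let $\kk\subseteq[-R,R]^{n+d}$ be a closed convex set and let $g\colon V\to\R$ be a convex function. They are given by an oracle. At a point $x\notin\kk$, it returns a closed halfspace which contains $x$ and misses $\kk$. At a point $x\in\kk$, it returns $g(x)$ and a subgradient of $g$ at $x$.

Let $(z^*,y^*)$ minimize $g$ over the mixed-integer points of $\kk$, with value $g^*$. We assume that $\kk_{z^*}$ contains a cube with edges of length $2\rho$, and that $g(z^*,\cdot)$ is $M$-Lipschitz on $\kk_{z^*}$ for the maximum norm. Only oracle calls are counted. We make no claim about the cost of finding a deep point.

\begin{corollary}\label{cor:oracle}
Let $0<\varepsilon\le2MR$. A mixed-integer point $x\in\kk$ with $g(x)\le g^*+\varepsilon$ can be found with at most
\[
1+35(n+4)\,2^n\Bigl(n\ln(2R+1)+d\ln\frac{2MR^2}{\rho\,\varepsilon}\Bigr)
\]
calls to the oracle.
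\end{corollary}

\begin{proof}
Shrink the cube towards $y^*$ by the factor $\tau=\varepsilon/(2MR)$. We obtain a set $E\subseteq\{z^*\}\times\kk_{z^*}$, of $d$-dimensional volume $(2\rho\tau)^d$, on which $g\le g^*+\varepsilon$.

Start with $\p^0=[-R,R]^{n+d}$. At step $i$, call the oracle at a point $x_i$ given by Theorem~\ref{th:lower-intro} for $\p^i$, with $h=1$. If $x_i\notin\kk$, let $H_i$ be the halfspace returned. If $x_i\in\kk$ and the subgradient $\xi$ is zero, then $x_i$ is optimal and we stop. Otherwise let $H_i=\{x:\langle\xi,x-x_i\rangle\ge0\}$. Put $\p^{i+1}=\p^i\setminus H_i$. We also stop if $S^L(\p^{i+1})=0$.

Suppose that none of $x_0,\dots,x_{i-1}$ is a solution. Then none of $H_0,\dots,H_{i-1}$ meets $E$, so that
\[
(2\rho\tau)^d\le S^L(\p^i)\le\exp\Bigl(-\frac i{35(n+4)2^n}\Bigr)(2R+1)^n(2R)^d .
\]
This bounds $i$. Hence the best feasible point found within the stated number of calls is a solution.
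\end{proof}

\section{The counterexample}

In this section $h=1$ and $d\ge4$. We normalize volumes in $\R^d$ so that the standard simplex has volume $1$. This does not affect the ratio $D(\p)/S^L(\p)$.

\subsection{Three simplices}

Consider the linear forms
\[
\ell_1(y)=y_1,\qquad\ell_2(y)=y_2,\qquad\ell_3(y)=-y_1-y_2
\]
on $\R^d$. Their sum is zero. For $i\in\{1,2,3\}$, let $\s_i$ be defined by the inequalities
\[
\ell_j(y)\le0\ \ (j\ne i),\qquad y_3,\dots,y_d\ge0,\qquad\ell_i(y)+y_3+\dots+y_d\le1 .
\]
The two forms $-\ell_j$, $j\ne i$, together with $y_3,\dots,y_d$, are a unimodular system of coordinates in which $\s_i$ is the standard simplex. So $\vol\s_i=1$. Moreover,
\begin{equation}\label{eq:signs}
0\le\ell_i\le1\ \text{ on }\s_i,\qquad\ell_i\le0\ \text{ on }\s_j\text{ for }j\ne i .
\end{equation}

The three simplices are contained in the polytope
\[
\q=\Bigl\{\,y:\ y_3,\dots,y_d\ge0,\ \ \max_i|\ell_i(y)|+y_3+\dots+y_d\le1\Bigr\},
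\]
which also contains the origin. This polytope is invariant under $(y_1,y_2)\mapsto(-y_1,-y_2)$. The hyperplanes $\ell_i=0$ cut it into six pieces, namely the $\s_i$ and their images under this symmetry. Therefore
\begin{equation}\label{eq:volq}
\vol\q=6,\qquad\vol\bigl(\q\cap\{\ell_i\ge0\}\bigr)=3 .
\end{equation}

\subsection{The polytope and its slices}

Let $n$ be a multiple of $3$. Give each index $j\in\{1,\dots,n\}$ the \emph{colour} $c(j)\in\{1,2,3\}$ which is congruent to $j$ modulo $3$. Give each non-zero $v\in\{0,1\}^n$ the colour $c(v)$ of the first index $j$ such that $v_j=1$.

\begin{definition}
Let $0<\delta<1$ and $\lambda=(1+\delta)/2$. The polytope $\p(n,d,\delta)\subset V$ is the convex hull of the following sets:
\begin{enumerate}[\rm(a)]
\item $\{v\}\times\s_{c(v)}$, for $v\in\{0,1\}^n$, $v\ne0$;
\item $\{-e_j\}\times\delta\,\s_{c(j)}$, for $j=1,\dots,n$;
\item $\{0\}\times\lambda\,\q$.
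\end{enumerate}
\end{definition}

It is rational when $\delta$ is rational.

\begin{lemma}\label{lem:slices}
The non-empty slices of $\p=\p(n,d,\delta)$ are exactly the sets listed in {\rm(a)}, {\rm(b)} and {\rm(c)}. Those in {\rm(a)} and {\rm(b)} satisfy the hypotheses of Lemma~\ref{lem:isolate}. In particular,
\begin{equation}\label{eq:total}
S^L(\p)=2^n-1+n\delta^d+6\lambda^d .
\end{equation}
\end{lemma}

\begin{proof}
The projection of $\p$ on $\R^n$ is $\conv(A)$, where $A=\{0,1\}^n\cup\{-e_1,\dots,-e_n\}$. It is contained in $[-1,1]^n$. The point $-e_j$ is the only point of $A$, and hence of $\conv(A)$, whose $j$th coordinate is $-1$. So the lattice points of $\conv(A)$ are the points of $A$.

The linear form $-z_j$ attains its maximum on $A$ only at $-e_j$. Let $v\in\{0,1\}^n$ have non-empty support $J$, and put
\[
\phi(z)=2\sum_{j\in J}z_j-\sum_{j\notin J}z_j .
\]
On $\{0,1\}^n$, this form attains its maximum $2|J|\ge2$ only at $v$. At the points $-e_j$, it is at most $1$. Thus every non-zero point of $A$ is a vertex of $\conv(A)$, and the slice over it is the prescribed one.

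It remains to determine $\p_0$. Let $r(z)=\lambda+(1-\lambda)(z_1+\dots+z_n)$. The set
\[
C=\{\,(z,y):r(z)\ge0,\ y\in r(z)\,\q\,\}
\]
is convex. We have $r(0)=\lambda$ and $r(-e_j)=\delta$, and $r(v)\ge1$ for every non-zero $v\in\{0,1\}^n$. Since $\s_i\subset\q$ and $0\in\q$, the set $C$ contains all the sets in (a), (b) and (c). Hence $\p\subseteq C$, and $\p_0=\lambda\q$. Formula \eqref{eq:total} follows from \eqref{eq:volq}.
\end{proof}

\subsection{The depth of the mixed-integer points}

\begin{proposition}\label{prop:depth}
For $\p=\p(n,d,\delta)$, we have
\[
D(\p)\le\max\Bigl(\gamma_d,\ 3\lambda^d+\frac n3\,\delta^d\Bigr).
\]
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:isolate} and~\ref{lem:slices}, a mixed-integer point $(z,y)\in\p$ with $z\ne0$ has depth at most $\gamma_d$.

Consider a point $(0,y)\in\p$. Since $\ell_1+\ell_2+\ell_3=0$, there is an index $i$ with $\ell_i(y)\ge0$. So $(0,y)$ belongs to the halfspace
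\[
H_i=\Bigl\{\,(z,y'):\ell_i(y')\ge\sum_{j:\,c(j)=i}z_j\Bigr\}.
\]
We use \eqref{eq:signs} to compute the volume of $H_i$ in each slice.
\begin{enumerate}[\rm(a)]
\item Let $z=v$ be a non-zero point of $\{0,1\}^n$. If $c(v)\ne i$, then $\ell_i\le0$ on the slice, while the right-hand side of the inequality is non-negative. If $c(v)=i$, then $\ell_i\le1$ on the slice, while the right-hand side is at least $1$. In both cases the volume is zero.
\item Let $z=-e_j$. If $c(j)\ne i$, then $\ell_i\le0$ on the slice and the right-hand side is $0$, so the volume is zero. Each of the $n/3$ slices with $c(j)=i$ contributes $\delta^d$.
\item For $z=0$, the volume is $3\lambda^d$, by \eqref{eq:volq}.
\end{enumerate}
Hence $S^L(\p\cap H_i)=3\lambda^d+\frac n3\delta^d$.
\end{proof}

\subsection{Choice of the parameters. Examples}

By \eqref{eq:total} and Proposition~\ref{prop:depth}, the polytope $\p(n,d,\delta)$ violates Conjecture~\ref{conj} as soon as
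\[
3\lambda^d+\frac n3\,\delta^d\le\gamma_d\qquad\text{and}\qquad6\lambda^d+n\delta^d>1 .
\]

\begin{example}
Let $d=4$, $n=222\,000$ and $\delta=1/25$, so that $\lambda=0.52$. Then, exactly,
\[
3\lambda^4+\frac n3\,\delta^4=0.40878848<0.4096=\gamma_4,
\qquad
6\lambda^4+n\delta^4=1.00701696 .
\]
Every mixed-integer point of this polytope has depth at most $\gamma_4$, whereas $S^L(\p)>2^n$.
\end{example}

\begin{proof}[Proof of Theorem~\ref{th:counter}]
Let $n_0=480\,000$ and $d\ge4$. The function
\[
f(\delta)=3\lambda^d+\frac{n_0}3\,\delta^d
\]
is continuous and increasing on $[0,1]$, with $f(0)\le3/16<1/\e-0.001$ and $f(1)>1$. So there is a rational $\delta\in(0,1)$ with
\begin{equation}\label{eq:choice}
\gamma_d-0.001\le f(\delta)\le\gamma_d .
\end{equation}
It satisfies $\delta^d\le3\gamma_4/n_0=25^{-4}$. We claim that
\begin{equation}\label{eq:margin}
\gamma_d-\tfrac13-\lambda^d>0.003 .
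\end{equation}

For $d=4$, we have $\lambda^4\le0.52^4<0.0732$ and $\gamma_4-\frac13>0.0762$.

For $d=5$, we have $\delta<0.08$, hence $\lambda^5<0.54^5<0.046$, while $\gamma_5-\frac13>0.068$.

For $d\ge6$, note that $\lambda^d$ is the power mean of exponent $1/d$ of the numbers $1$ and $\delta^d$. A power mean increases with its exponent and with its arguments, and $\delta^d\le25^{-4}<0.12^6$. Therefore $\lambda^d<0.56^6<0.031$, while $\gamma_d-\frac13>1/\e-\frac13>0.034$. This proves \eqref{eq:margin}.

Let $\p=\p(n_0,d,\delta)$. Proposition~\ref{prop:depth} and \eqref{eq:choice} give $D(\p)\le\gamma_d$. By \eqref{eq:total}, \eqref{eq:choice} and \eqref{eq:margin},
\[
S^L(\p)=2^{n_0}-1+3f(\delta)-3\lambda^d
\ge2^{n_0}+3\bigl(\gamma_d-\tfrac13-\lambda^d-0.001\bigr)>2^{n_0}+0.006 .
\]
So the inequality of the theorem holds for $n=n_0$, with the constant $\kappa$ defined by
\[
1-\kappa=\bigl(1+0.006\cdot2^{-n_0}\bigr)^{-1}.
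\]
This constant does not depend on $d$. By Lemma~\ref{lem:product}, the same inequality holds for $[0,1]^{n-n_0}\times\p$, for every $n\ge n_0$. Finally, $\gamma_d$ tends to $1/\e$, so $(1-\kappa)\gamma_d<1/\e$ for all sufficiently large $d$.
\end{proof}

\begin{remark}
Much smaller values of $n$ suffice when $d$ is large. Take $n_0=1200$ in the above proof. Then $\delta^d\le\gamma_d/400$. As $d\to\infty$, the power mean tends to the geometric mean, so that
\[
\limsup_{d\to\infty}\lambda^d\le(400\,\e)^{-1/2}<0.031 .
\]
Thus \eqref{eq:margin} holds for all large $d$, and both forms of Conjecture~\ref{conj} already fail for $n=1200$.
\end{remark}

\end{document}
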